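\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{introcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\bN}{\mathbb N}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}
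\newcommand{\wh}{\widehat}
\newcommand{\Cat}{\mathbf{Cat}}\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\CMon}{\mathbf{CMon}}\newcommand{\CRig}{\mathbf{CRig}}
\newcommand{\CAlg}{\mathbf{CAlg}}\newcommand{\Fin}{\mathbf{Fin}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Higher vector bundles and iterated algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, for every $n$, that the group completion of the classifying space of
Kapranov--Voevodsky $n$-vector spaces is the $(n-1)$-fold iterated algebraic
$K$-theory of $ku$, as an $E_\infty$ ring spectrum. Thus $n$-vector bundles give
a cohomology theory of chromatic height exactly $n$. The proof iterates a
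multiplicative infinite loop space machine. Its main step shows that $K$-theory
is unchanged when the mapping spaces of a semiadditive $\infty$-category are
group completed. This proves the conjecture of Baas, Dundas and Rognes on the
$K$-theory of rig categories, with no hypotheses on the rig category. We also
find the exact stable range: the comparison map from $n$-vector bundles of rank
$k$ to bundles of module spectra is $(k-1)$-connected and is not $k$-connected.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Classes in topological $K$-theory have geometric representatives, namely formal
differences of vector bundles. Finding comparable representatives for theories
of higher chromatic height is an old problem. Baas, Dundas and Rognes \cite{BDR}
proposed to attack it by categorifying linear algebra. A $2$-vector space, in the
sense of Kapranov and Voevodsky \cite{KV}, is a finite power of the category of
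complex vector spaces, and a map of $2$-vector spaces is a matrix of vector
spaces. Very few such matrices are invertible, since dimensions cannot be
negative. One therefore calls a square matrix a weak equivalence if the matrix of
its dimensions has determinant $\pm1$. Weak equivalences are the transition
functions of $2$-vector bundles.

It was conjectured in \cite[\S5]{BDR} that the $K$-theory built from these
matrices is $K(ku)$ and, more generally, that the $K$-theory of a symmetric
bimonoidal category agrees with that of its ring spectrum. Baas, Dundas, Richter
and Rognes \cite{BDRR1,BDRR2} proved this for rig categories that are groupoids
and in which every translation functor $X\oplus-$ is faithful. That covers vector
spaces. Osorno \cite{Os} showed that their equivalence is one of spectra.

The construction invites repetition. Matrices of $2$-vector spaces define
$3$-vector spaces, and so on, and one expects to arrive at the iterated
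$K$-theory spectra $K^m(ku)=K(\cdots K(ku)\cdots)$; see the discussion in
\cite{LSW}. Two things stand in the way. The comparison has to be multiplicative,
because each step forms matrices over the output of the previous one. Moreover,
that output is no longer a groupoid, so the known theorem does not apply to it.
We know of no earlier result for $n\geq3$.

A related construction is that of Guillou, May, Merling and Osorno \cite{GMMO}.
They use that a coherently commutative addition carries its own multiplication,
$jk$ being a sum of $j$ copies of $k$. From this pairing they build a
multicategory on which $K$-theory is a multifunctor. Such a multifunctor can be
applied to all the hom objects of a $2$-category at once. Their application,
completed in \cite{GM}, is to spans of finite $G$-sets. We apply an analogous
operation to categories of matrices and determine what it does to $K$-theory.
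Iteration requires commutative rings, and the multifunctor of \cite{GMMO} is not
symmetric, so we work with the symmetric $\infty$-categorical machine of
\cite{GGN}.

We write $\wh A$ for the group completion of a commutative monoid $A$ in spaces.
For a semiadditive $\infty$-category $\cC$, we let $\wh\cC$ be the additive
$\infty$-category obtained by group completing its mapping spaces. Let $W\cC$ be
the classifying space of the subcategory of maps that become invertible in
$\wh\cC$. A \emph{rig} is a ring space without negatives. For a rig $R$, the
monoid $GL_k(R)$ consists of the $k\times k$ matrices that become invertible over
$\wh R$, and $BGL(R)=\colim_k BGL_k(R)$. Precise definitions are in
Sections \ref{sec:prelim} and \ref{sec:W}.

\begin{introthm}\label{A}
For every small semiadditive $\infty$-category $\cC$, the natural map
$\lambda\colon W\cC\to\wh\cC^{\simeq}$ becomes an equivalence after group
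completion. The resulting equivalence $\wh{W\cC}\simeq K^\oplus(\wh\cC)$ with
direct sum $K$-theory is an equivalence of symmetric multifunctors. For every rig
$R$, the map $BGL(R)\to BGL(\wh R)$ is an equivalence.
\end{introthm}

By the group completion theorem, the last sentence gives the general form of the
conjecture.

\begin{introcor}
Let $\cR$ be any small rig category and let $\wh R$ be its ring spectrum. Then
\[ \Omega B\Big(\coprod_k |BGL_k(\cR)|\Big)\simeq
   \Omega B\Big(\coprod_k BGL_k(\wh R)\Big)\simeq \bZ\times BGL(\wh R)^+. \]
\end{introcor}

Let $V_1=\coprod_k BU(k)$ and $V_{n+1}=\coprod_k BGL_k(V_n)$. We show in
Section~\ref{sec:nvect} that each $V_n$ is a commutative rig, so that this makes
sense, and that $V_n$ is the classifying space of the higher category of
$n$-vector spaces and weak equivalences.

\begin{introthm}\label{B}
For every $n\geq1$ there is an equivalence of $E_\infty$ ring spectra
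\[ \wh V_n\simeq K^{n-1}(ku). \]
In particular, $\wh V_n$ has chromatic height exactly $n$ at every prime.
\end{introthm}

Theorem~\ref{A} says nothing about bundles of a fixed rank. Our last result does.
To our knowledge it is new even for $2$-vector bundles, and even for $R=\bN$.

\begin{introthm}\label{C}
Let $R$ be a rig with $\pi_0R=\bN$ and let $k\geq2$. The fiber of
\[ BGL_k(R)\longrightarrow BGL_k(\wh R) \]
admits a $(k-1)$-connected map to the sphere $S^{k-1}$. Hence the displayed map
is $(k-1)$-connected and is not $k$-connected.
\end{introthm}

An \emph{$n$-vector bundle of rank $k$} on a CW complex $X$ is a map from $X$ to
the $k$th component of $V_n$, taken up to homotopy. For $n=2$, Baas, B\"okstedt
and Kro \cite{BBK} identify these with concordance classes of the charted bundles
of \cite{BDR}. Theorems \ref{B} and \ref{C} combine as follows.

\begin{introcor}
Let $n,k\geq2$. The function from $n$-vector bundles of rank $k$ on $X$ to
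equivalence classes of bundles of free $K^{n-2}(ku)$-modules of rank $k$ on $X$
is surjective if $\dim X\leq k-1$ and bijective if $\dim X\leq k-2$.
\end{introcor}

\begin{rem}
Our $n$-vector spaces are the coordinatized ones, built from matrices. For
$n\geq3$ there is a larger notion that includes all fusion categories, and we
make no claim about it. For $n\geq3$ we also do not develop a theory of charted
bundles.
\end{rem}

\subsection{A road map}
The proofs of Theorems \ref{A} and \ref{B} are organized around the following
diagram, whose vertical arrows are group completions.
\begin{equation}\label{road}
\xymatrix@C=3em{
\CRig \ar[r]^-{\cM}\ar[d] & \CAlg(\Cat^{\oplus}) \ar[r]^-{W}\ar[d] & \CRig\ar[d]\\
\CAlg(\Sp_{\geq0}) \ar[r]_-{\cM} & \CAlg(\Cat^{\mathrm{add}}) \ar[r]_-{K^\oplus}
 & \CAlg(\Sp_{\geq0})}
\end{equation}
Here $\cM$ forms the category of matrices. The left square commutes for formal
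reasons, as we explain in Section~\ref{sec:prelim}. We construct $W$ in
Section~\ref{sec:W} and prove that the right square commutes in
Section~\ref{sec:A}, where we also return to finite $G$-sets. The top row ends
where it begins, and we iterate it in Section~\ref{sec:nvect}.

Section~\ref{sec:range} proves Theorem~\ref{C} by a different argument. We spread
the fiber over a sphere of linear functionals and show that it is contractible
over every irrational point. That calculation uses that multiplication is repeated
addition. A lemma about lattice cones is
deferred to Section~\ref{sec:cones}.

\subsection{Sources}
The block matrices in Section~\ref{sec:doubling} are those of \cite{BDRR1}. What
is new there is the way they are used, which needs no categorical model of ring
completion and therefore no hypotheses. Representing a group completion by pairs
modulo the diagonal goes back to Quillen's $S^{-1}S$ construction. Part (i) of
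Lemma~\ref{cones} is in substance known from the theory of dimension groups
\cite{Rie}; we include a proof.

\section{Preliminaries on rigs and semiadditive categories}\label{sec:prelim}

We recall the multiplicative machine in the form that we need, and then apply it
to mapping spaces. We use the language of \cite{HA}. The classifying space of an
$\infty$-category $\cC$ is $|\cC|$ and its core is $\cC^\simeq$. A map of spaces
is $c$-connected if its fibers are $(c-1)$-connected. A \emph{symmetric
multifunctor} between symmetric monoidal $\infty$-categories means a lax
symmetric monoidal functor.

\subsection{Commutative monoids and rigs}\label{sec:GGN}
Let $\cX$ be a cartesian closed presentable $\infty$-category, such as spaces or
$\Cat_\infty$. We use the following results of \cite{GGN}.
\begin{enumerate}
\item The $\infty$-category $\CMon(\cX)$ of commutative monoids has a closed
symmetric monoidal structure for which the free functor is symmetric monoidal.
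A product preserving left adjoint $\cX\to\cX'$ induces a symmetric monoidal
functor on commutative monoids, whose right adjoint is a symmetric multifunctor.
\item Algebras in $\CMon(\cX)$ are called \emph{rigs}. Commutative rigs are the
models of an algebraic theory (see also \cite{CHLL}). Thus any product preserving
functor preserves them, and their limits and sifted colimits are computed in
$\cX$.
\item For spaces, group completion is a symmetric monoidal localization of
$\CMon$ onto the $\infty$-category $\Sp_{\geq0}$ of connective spectra.
\item Regarding an $\infty$-category with finite coproducts as a commutative
monoid in $\Cat_\infty$ is a symmetric multifunctor. The multimorphisms in its
source are the functors that preserve finite coproducts in each variable.
\end{enumerate}
We write $\CRig$ for commutative rigs in spaces. Its initial object is the
groupoid $\Fin^\simeq$ of finite sets. We also use the group completion theorem
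\cite{MS}: for $A\in\CMon$, we have $H_*(\wh A)=H_*(A)[(\pi_0A)^{-1}]$.

\subsection{Local group completion}
Let $\Cat^\oplus$ be the $\infty$-category of small semiadditive
$\infty$-categories and functors that preserve finite sums. It is symmetric
monoidal, with the multimorphisms described in (4) \cite{Har}. The mapping spaces
of $\cC\in\Cat^\oplus$ are commutative monoids, and $\cC$ is \emph{additive} if
they are grouplike. Let $\Cat^{\mathrm{add}}$ be the full subcategory of additive
objects.

\begin{lem}\label{local}
There is a symmetric monoidal localization $\cC\mapsto\wh\cC$ of $\Cat^\oplus$
onto $\Cat^{\mathrm{add}}$. Its unit $L\colon\cC\to\wh\cC$ is essentially
surjective and is a group completion on mapping spaces. These properties
characterize $L$ among sum preserving functors to additive $\infty$-categories.
\end{lem}

\begin{proof}
The sifted cocompletion of $\cC$ is
$\cP_\Sigma(\cC)=\Fun^\times(\cC^{op},\CMon)$. By \cite{GGN}, objectwise group
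completion is the universal left adjoint from it to an additive presentable
$\infty$-category, namely $\Fun^\times(\cC^{op},\Sp_{\geq0})$. Let $\wh\cC$ be
the full subcategory on the images of the representable functors. The Yoneda
lemma gives $\wh\cC(X,Y)=\wh{\cC(X,Y)}$. These images are compact projective
generators, so $\Fun^\times(\cC^{op},\Sp_{\geq0})=\cP_\Sigma(\wh\cC)$. Mapping
into $\cP_\Sigma(\cA)$ shows that $L$ induces an equivalence
$\Fun^\oplus(\wh\cC,\cA)\simeq\Fun^\oplus(\cC,\cA)$ for additive $\cA$. Since
$\Fun^\oplus(\cC,\cA)$ is again additive, the localization is compatible with
tensor products, and \cite[2.2.1.9]{HA} applies. A functor $\cC\to\cA$ with the
stated properties extends to a fully faithful and essentially surjective functor
$\wh\cC\to\cA$.
\end{proof}

We use the same names for objects of $\cC$ and their images in $\wh\cC$. For an
additive $\cA$, we write $K^\oplus(\cA)$ for the group completion of
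$\cA^\simeq$. The $K$-theory of a connective ring spectrum is $K^\oplus$ of its
finitely generated projective modules \cite[VI.7]{EKMM}, \cite[\S8]{GGN}. If its
$\pi_0$ is $\bZ$, all such modules are free.

\subsection{Matrices}
For a rig $R$, let $\cM(R)$ be the $\infty$-category of the right $R$-modules
$R^k$ in $\CMon$. Its mapping spaces are spaces of matrices. By
Lemma~\ref{local}, extension of scalars identifies $\wh{\cM(R)}$ with
$\cM(\wh R)$. If $R$ is commutative, $\cM(R)$ is a commutative algebra in
$\Cat^\oplus$ and this identification is symmetric monoidal. That is the left
square of \eqref{road}.

Let $GL_k(R)$ be the monoid of endomorphisms of $R^k$ that $L$ inverts. It
consists of the matrices that are invertible over the ring $\pi_0\wh R$.

\begin{rem}
Matrices over a rig category $\cR$ form a bicategory \cite{KV,BDR,JY}. Replacing
its hom categories by their classifying spaces gives an $\infty$-category in
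which block sum is a biproduct. This is $\cM(R)$, where $R=|\cR|$ is the
endomorphism rig of the object $1$. Thus $BGL_k(R)$ is the space
$|BGL_k(\cR)|$ of \cite{BDR}. By the ring spectrum of $\cR$ we mean $\wh R$. The
last sentence of Lemma~\ref{local} shows that any machine which group completes
the hom objects compatibly with composition gives the same answer. Point-set
multifunctors designed for this purpose are constructed in \cite{EM,GMMO,Yau}.
\end{rem}

\section{The multifunctor $W$}\label{sec:W}

Here we construct the upper right arrow of \eqref{road} and the map that compares
the two ways around the right square.

\begin{defn}
A map in $\cC\in\Cat^\oplus$ is a \emph{weak equivalence} if $L$ inverts it. The
subcategory of weak equivalences is
$w\cC=\cC\times_{\wh\cC}\wh\cC^\simeq$. We set $W\cC=|w\cC|$ and let
$\lambda\colon W\cC\to\wh\cC^\simeq$ be induced by the projection.
\end{defn}

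\begin{prop}\label{Wmulti}
The functor $W\colon\Cat^\oplus\to\CMon$ is a symmetric multifunctor, and
$\lambda$ is a map of symmetric multifunctors.
\end{prop}

\begin{proof}
By Lemma~\ref{local} and items (1) and (4) of Section~\ref{sec:GGN}, the diagram
$\cC\to\wh\cC\leftarrow\wh\cC^\simeq$ consists of symmetric multifunctors
$\Cat^\oplus\to\CMon(\Cat_\infty)$ and maps between them. Limits of symmetric
multifunctors exist and are computed objectwise. The pullback is $w\cC$. Now
apply $|-|$, which is a product preserving left adjoint.
\end{proof}

For a commutative rig $R$ with $\pi_0R=\bN$, weak equivalences in $\cM(R)$ are
square matrices. Therefore
\begin{equation}\label{WM}
W\cM(R)=\coprod_{k\geq0}BGL_k(R),
\end{equation}
and this is again a commutative rig with $\pi_0=\bN$. Its addition is block sum
and its multiplication is the Kronecker product. On permutation matrices, the
latter is the intrinsic pairing $\Sigma_j\times\Sigma_k\to\Sigma_{jk}$ from which
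the constructions of \cite{GMMO} begin.

\section{From weak equivalences to equivalences}\label{sec:A}

We prove Theorem~\ref{A} by showing that each fiber of $\lambda$ is contracted by
one doubling of the rank. We then give an equivariant application.

\subsection{Formal differences}
For a space $Y$ with an action of a monoid $A$, we write $Y_{hA}$ for the
homotopy orbits, that is, the realization of the bar construction.

\begin{lem}\label{diff}
Let $A\in\CMon$ act on $A\times A$ and on $\wh A\times\wh A$ by diagonal
translation. Then $(A\times A)_{hA}\to(\wh A\times\wh A)_{hA}$ is an equivalence.
\end{lem}

\begin{proof}
Finite products in $\CMon$ are coproducts, and realizations are computed in
spaces. The two bar constructions therefore compute the pushouts in $\CMon$ of
\[ A\times A\leftarrow A\to0 \qquad\text{and}\qquad
   \wh A\times\wh A\leftarrow A\to0. \]
Both pushouts are grouplike, since $(a,b)+(b,a)$ lies on the diagonal. Group
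completion preserves pushouts, and it turns the map between these two diagrams
into an equivalence.
\end{proof}

\subsection{The doubling homotopy}\label{sec:doubling}
Let $\cW$ be a full subcategory of $w\cC$ and let $X\in\cC$. Since colimits of
spaces commute with pullback, the fiber of $|\cW|\to\wh\cC^\simeq$ over $X$ is
\[ T_\cW(X)=\colim_{M\in\cW}\ \wh\cC^\simeq(X,M). \]

\begin{prop}\label{double}
Let $\cW$ and $\cW'$ be full subcategories of $w\cC$ such that $\cW'$ contains
$X\oplus X$ and contains $M\oplus X$ for all $M\in\cW$. Then the map
$T_\cW(X)\to T_{\cW'}(X\oplus X)$ induced by $-\oplus X$ factors through a
contractible space.
\end{prop}

\begin{proof}
We may assume that $\cW$ and $\cW'$ are closed under equivalence. Let
$\cC[X]\subset\cC_{/X}$ be the full subcategory on the projections
$iM=(M\oplus X\to X)$. Pullback along $0\to X$ defines a functor $\cC[X]\to\cC$
that is left inverse to $i$. Let $p\colon\cP\to\cW$ be its base change along
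$\cW\to\cC$. We have
\[ \cP(iM,iM')=w\cC(M,M')\times\cC(X,M'). \]
The pair $(f,x)$ is the matrix $\mat fx01$, and $p(f,x)=f$. Each such matrix is a
weak equivalence, so there is a forgetful functor $u\colon\cP\to\cW'$.

Precomposition with $i(f)=(f,0)$ does not change the second coordinate. Thus
$i(f)$ is $p$-cocartesian, and $p$ is a cocartesian fibration. Its fiber over $M$
has the single object $iM$, up to equivalence. Since $i$ preserves products, $iM$
is a commutative monoid in $\cC[X]$. Its monoid of sections is $A=\cC(X,M)$, and
$A$ acts on $iM$ by translation. After pullback along $0\to X$, this action
factors through $\cC(0,M)=*$. We obtain a map of monoids from $A$ to the
endomorphisms of $iM$ in the fiber of $p$. It sends $x$ to $(1,x)$, so it is an
equivalence.

Regard $X\oplus X$ as an object over $X$ by the codiagonal. For $N\in\cP$, let
$Q(N)$ be the space of weak equivalences $X\oplus X\to N$ over $X$ in $\cC$. Let
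$\wh Q(N)$ be the space of equivalences $X\oplus X\to N$ over $X$ in $\wh\cC$.
These are functors on $\cP$, and $L$ gives a map $Q\to\wh Q$. We claim that
\begin{equation}\label{QQ}
\colim_\cP Q\longrightarrow\colim_\cP\wh Q
\end{equation}
is an equivalence.

Left Kan extension along a cocartesian fibration is computed by colimits over the
fibers, so it suffices to check this on the fiber over each $M$. A map
$X\oplus X\to iM$ over $X$ is a pair of sections $(a,b)$, with matrix $\mat ab11$,
and $A$ acts on these pairs by diagonal translation. In $\wh\cC$ we have
\[ \begin{pmatrix}a&b\\1&1\end{pmatrix}=
   \begin{pmatrix}1&b\\0&1\end{pmatrix}
   \begin{pmatrix}a-b&0\\0&1\end{pmatrix}
   \begin{pmatrix}1&0\\1&1\end{pmatrix}. \]
Hence $Q(iM)\subset A\times A$ and $\wh Q(iM)\subset\wh A\times\wh A$ consist of
the components on which $a-b$ is invertible. This condition is invariant under
the action. The map $Q(iM)_{hA}\to\wh Q(iM)_{hA}$ is therefore the restriction of
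the equivalence of Lemma~\ref{diff} to corresponding unions of components. This
proves the claim.

Let $\sigma=\mat1011$. It is an automorphism of $X\oplus X$ in $\wh\cC$, and its
composite with the second projection is the codiagonal. The rule
$\psi\mapsto(\psi\oplus1)\sigma$ is a natural map
$\wh\cC^\simeq(X,M)\to\wh Q(iM)$. Together with $i$ and $u$, it gives a
commutative diagram
\[\xymatrix{
& \colim_\cP Q\ar[r]\ar[d]_{\simeq}
& \colim_{N\in\cW'}w\cC(X\oplus X,N)\ar[d]\\
T_\cW(X)\ar[r] & \colim_\cP\wh Q\ar[r] & T_{\cW'}(X\oplus X).}\]
The upper right corner is the colimit of a corepresentable functor, so it is
contractible. The bottom composite is the map in the statement followed by the
self-equivalence $\sigma^*$.
\end{proof}

\subsection{The proof of Theorem~\ref{A}}
First let $R$ be a rig. Let $T_k$ be the fiber of $BGL_k(R)\to BGL_k(\wh R)$.
Apply Proposition~\ref{double} to $X=R^k$ in $\cM(R)$, with $\cW$ and $\cW'$
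spanned by $R^k$ and $R^{2k}$. It shows that $T_k\to T_{2k}$ is null homotopic.
Hence the fiber $\colim_kT_k$ of $BGL(R)\to BGL(\wh R)$ is contractible.

Now let $\cC$ be arbitrary and write $T=T_{w\cC}$. The functors $W$, $L$, the
core and group completion commute with filtered unions of full subcategories
closed under sums. We may therefore assume that $\cC$ is generated under sums by
finitely many objects. Let $E$ be their sum. For each $Y\in\cC$ there are $Y'$
and $j$ with $Y\oplus Y'\simeq E^j$. The map $T(Y)\to T(Y\oplus E^j)$ factors
through $T(Y)\to T(Y\oplus Y)$, so it is null homotopic.

Form the telescopes of $W\cC$ and $\wh\cC^\simeq$ along $-\oplus E$. The fibers of
the map between them are the spaces $\colim_jT(Y\oplus E^j)$. These are nonempty,
and we have just shown that they are contractible. So the telescopes are
equivalent. Inverting $E$ inverts all of $\pi_0$, and the group completion
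theorem shows that $\wh\lambda$ is a homology isomorphism. A homology isomorphism
of infinite loop spaces is an equivalence. The multiplicative statement follows
from Proposition~\ref{Wmulti} and item (3) of Section~\ref{sec:GGN}. \qed

\subsection{Spans of finite $G$-sets}
Let $G$ be a finite group and let $\cC_G$ be the $(2,1)$-category of spans of
finite $G$-sets. The theorem of \cite{GM}, which rests on the multiplicative
Barratt--Priddy--Quillen theorem of \cite{GMMO}, identifies $\wh\cC_G$ with the
full subcategory of $G$-spectra on the objects $\Sigma^\infty S_+$. For this
$\infty$-categorical form of it, see \cite[Appendix A]{CMNN}. Geometric fixed
points detect equivalences. Thus a span $S\leftarrow U\to S'$ is a weak
equivalence if and only if, for every subgroup $H$, the map
$\bZ[S^H]\to\bZ[S'^H]$ defined by $U^H$ is invertible.

\begin{cor}
The group completion of $W\cC_G$ agrees in positive degrees with the algebraic
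$K$-theory of compact $G$-spectra.
\end{cor}

\begin{proof}
Compact $G$-spectra are the perfect modules over the endomorphism ring spectrum
of $\bigvee_H\Sigma^\infty G/H_+$, which is connective. Every finitely generated
projective module over it is a retract of an object of $\wh\cC_G$. Apply
cofinality and Theorem~\ref{A}.
\end{proof}

\section{From $n$-vector spaces to iterated $K$-theory}\label{sec:nvect}

We first iterate \eqref{road}. We then check that the spaces so obtained are the
classifying spaces of the expected higher categories.

\subsection{The proof of Theorem~\ref{B}}
Let $V_1$ be any commutative rig with $\pi_0V_1=\bN$ and define
$V_{n+1}=W\cM(V_n)$. By \eqref{WM}, each $V_n$ is a commutative rig with
$\pi_0=\bN$, and $V_{n+1}=\coprod_kBGL_k(V_n)$. The case of the introduction is
$V_1=\coprod_kBU(k)$ under direct sum and tensor product, for which
$\wh V_1=ku$. One may also start from the vector spaces over a discrete field
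$F$, or from $\Fin^\simeq$. These give $\wh V_1=K(F)$ and the sphere spectrum.

\begin{thm}
For each $n\geq1$, we have $\wh V_n\simeq K^{n-1}(\wh V_1)$ as $E_\infty$ ring
spectra.
\end{thm}

\begin{proof}
Theorem~\ref{A} gives equivalences of $E_\infty$ ring spectra
\[ \wh V_{n+1}\simeq K^\oplus\big(\wh{\cM(V_n)}\big)
   \simeq K^\oplus\big(\cM(\wh V_n)\big). \]
Since $\pi_0\wh V_n=\bZ$, the last term is $K(\wh V_n)$. Induct on $n$.
\end{proof}

The height of an $E_\infty$ ring at a prime is the largest $m$ for which its
$T(m)$-localization is nonzero. The redshift theorem says that $K$ raises any
finite height $m\geq0$ by exactly one. The upper bound is due to
\cite{CMNN,LMMT} and the lower bound to \cite{BSY}, following \cite{Yuan}. Since
$ku$ has height $1$, this completes the proof of Theorem~\ref{B}.

\subsection{The higher category of $n$-vector spaces}
Let $R$ be a commutative rig with an augmentation $\dim\colon R\to\bN$. Let
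\[ u\cM(R)=\cM(R)\times_{\cM(\bZ)}\cM(\bZ)^\simeq \]
be the subcategory of matrices whose dimension matrix is invertible over $\bZ$.
It is a commutative rig in $\Cat_\infty$. Using the unit
$\Fin^\simeq\to u\cM(R)^\simeq$, define
\[ N_pR=\Map([p],u\cM(R))\times_{(u\cM(R)^\simeq)^{p+1}}(\Fin^\simeq)^{p+1}. \]
This is a simplicial commutative rig, augmented by cardinality. A point of $N_pR$
consists of finite sets $S_0,\dots,S_p$ and a string of such matrices between
them. The construction can be repeated, and we set
\[ (n\mathbf{Vect})_{p_1,\dots,p_{n-1}}=N_{p_1}\cdots N_{p_{n-1}}V_1. \]
Its objects are finite sets. Its morphisms are matrices of $(n-1)$-vector spaces
with invertible dimension matrix, and its higher cells are matrices of cells in
$(n-1)\mathbf{Vect}$. For $n=2$ it is the nerve of the bicategory used in
\cite{BDR}.

\begin{prop}
The multisimplicial space $n\mathbf{Vect}$ is an $(n-1)$-fold Segal space, and
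its realization is $V_n$.
\end{prop}

\begin{proof}
The fiber of $N_pR\to(\Fin^\simeq)^{p+1}$ over a given tuple of sets is a
disjoint union of finite products of fibers of $\dim$. Hence $N_p$ preserves
pullbacks and realizations of augmented commutative rigs. Moreover, $N_\bullet R$
is a Segal space and $N_0R=\Fin^\simeq$ does not depend on $R$. The first claim
follows by induction. The map from $N_\bullet R$ to the complete Segal space of
$u\cM(R)$ is fully faithful and essentially surjective, so it is an equivalence
on realizations \cite{Rezk}. When $\pi_0R=\bN$ we have $u\cM(R)=w\cM(R)$, and
thus $|N_\bullet R|\simeq W\cM(R)$. Realize one variable at a time, beginning with
the innermost.
\end{proof}

\section{The stable range}\label{sec:range}

We prove Theorem~\ref{C}. Throughout, $R$ is a rig with $\pi_0R=\bN$ and
$k\geq2$. For a space $A$ and $v\in\pi_0A$, we write $A(v)$ for the component
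of $v$.

\subsection{Cones and functionals}
Let $\cT$ be the $\infty$-category of pairs $(M,\phi)$, where $M$ is a free
$R$-module of rank $k$ and $\phi\colon\wh M\to\wh R^k$ is an equivalence of
modules. It is the fiber of the functor from the one-object $\infty$-category
$GL_k(R)$ to the space $BGL_k(\wh R)$. Thus $|\cT|$ is the fiber $T_k$ that we
want to study.

A \emph{unimodular cone} is a submonoid of $\bZ^k$ generated by a basis. An
object of $\cT$ determines the unimodular cone $C(M)=\phi(\pi_0M)$. Every
unimodular cone occurs, and a map $M\to M'$ forces $C(M)\subset C(M')$.

Let $S\cong S^{k-1}$ be the sphere of rays in $\Hom(\bZ^k,\bR)$. For $x\in S$ put
\[ P_x=\{v\in\bZ^k\mid x(v)>0\}\cup\{0\}. \]
Call $x$ \emph{rational} if the ray contains an integral functional. There are
countably many rational points, and we let $S'$ be their complement. Define
\[ U(M)=\{x\in S\mid C(M)\subset P_x\}. \]
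This is an open simplex in $S$. Let $\cT_x\subset\cT$ be the full subcategory on
the objects with $x\in U(M)$. We prove the following lemma in
Section~\ref{sec:cones}.

\begin{lem}\label{cones}
Let $x\in S'$.
\begin{enumerate}
\item[(i)] Every finite subset of $P_x$ lies in a unimodular cone contained in
$P_x$.
\item[(ii)] Let $C_0\subset C_1\subset\cdots$ be unimodular cones with union
$P_x$, and let $0\neq v\in P_x$. Then the least coordinate of $v$ in the basis of
$C_j$ tends to infinity with $j$.
\end{enumerate}
\end{lem}

The sets $U(M)$ cover $S$. For irrational points this follows from (i). A
primitive integral functional takes the value $1$ on every member of some basis,
which handles the rational points.

\subsection{The proof that $\cT_x$ is contractible}
Fix $x\in S'$. By Lemma~\ref{cones}(i), we can choose unimodular cones
$C_0\subset C_1\subset\cdots$ with union $P_x$. We lift them to a sequence
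$M_0\to M_1\to\cdots$ in $\cT_x$, with each $M_j=R^k$. Given $(M_j,\phi_j)$,
choose $g_j\in GL_k(R)$ lifting the matrix of $C_j\subset C_{j+1}$, and put
$\phi_{j+1}=\phi_j\wh g_j^{\,-1}$. Let $M_\infty=\colim_jM_j$. It maps to
$\wh R^k$, and $\pi_0M_\infty=P_x$.

\begin{lem}\label{homology}
For $0\neq v\in P_x$, the map $M_\infty(v)\to\wh R^k(v)$ is a homology
isomorphism.
\end{lem}

\begin{proof}
It suffices to use coefficients in an arbitrary field $F$. Addition and the
diagonal make $H=H_*(R;F)$ a bialgebra. It is graded by degree and also by
weight, meaning the component in $\pi_0R=\bN$. Its part of degree zero is $F[t]$,
and $H_*(\wh R;F)=H[t^{-1}]$.

Each entry of $g_j$ lies in the component of a sum $1+\dots+1$, so multiplication
by that entry is homotopic to repeated addition. Therefore $g_j\colon R^k\to R^k$
is homotopic to a composite of diagonals, projections, permutations, additions
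and zero maps. It follows that, for any sub-bialgebra $H'\subset H$ containing
$t$, the map $g_j$ preserves $(H')^{\otimes k}$ and $\wh g_j$ preserves
$H'[t^{-1}]^{\otimes k}$.

Every element of a coalgebra lies in a finite dimensional subcoalgebra. Hence $H$
is the filtered union of sub-bialgebras $H'$ that are generated as algebras by
$t$ and finitely many bihomogeneous elements of positive degree. Fix such an
$H'$ and a degree $d$. Each $H'_e$ is a finitely generated $F[t]$-module, graded
by weight. So $H'_e\to H'_e[t^{-1}]$ is an isomorphism in all large weights. Thus
\[ (H')^{\otimes k}\longrightarrow H'[t^{-1}]^{\otimes k} \]
is an isomorphism in degree $d$ whenever all $k$ weights are large.

At the $j$th stage, the weights that we need are the coordinates of $v$ in the
basis of $C_j$. They tend to infinity by Lemma~\ref{cones}(ii). We therefore get
an isomorphism on passing to the colimit over $j$. Passing next to the colimit
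over $H'$ gives
\[ \colim_jH_d(M_j(v);F)\cong\colim_jH_d(\wh M_j(v);F)=H_d(\wh R^k(v);F).
   \qedhere \]
\end{proof}

\begin{prop}\label{stalk}
For $x\in S'$, the space $|\cT_x|$ is contractible.
\end{prop}

\begin{proof}
Let $\cB$ be defined like $\cT_x$, except that $\phi$ is replaced by an
isomorphism $\pi_0\wh M\cong\bZ^k$. Let $v_1,\dots,v_k$ be the basis of $C(M)$.
The space $\cB(M,M')$ is $\prod_iM'(v_i)$ if $C(M)\subset C(M')$, and it is empty
otherwise. Thus the homotopy category of $\cB$ is equivalent to the poset of
unimodular cones in $P_x$. This poset is directed by Lemma~\ref{cones}(i), so
$|\cB|$ is simply connected.

Let $Z(M)$ be the space of module maps $\wh M\to\wh R^k$ that induce the given
isomorphism on $\pi_0$, and let $Y(M)=\colim_j\cB(M,M_j)$. Both are contravariant
functors on $\cB$. The compatible points $\phi_j\in Z(M_j)$ define a natural map
$Y\to Z$, whose value at $M$ is
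\[ \prod_iM_\infty(v_i)\longrightarrow\prod_i\wh R^k(v_i). \]
By Lemma~\ref{homology}, this is a homology isomorphism. Hence so is
$\colim Y\to\colim Z$. The source is contractible, since $Y$ is a sequential
colimit of representable functors. The target is $|\cT_x|$, since $\cT_x\to\cB$
is the right fibration classified by $Z$. Thus $|\cT_x|$ is acyclic.

The functor $Z$ inverts all maps, so $Z(M)$ is the fiber of $|\cT_x|\to|\cB|$. It
is a component of an infinite loop space. Since $|\cB|$ is simply connected,
$\pi_1|\cT_x|$ is a quotient of the abelian group $\pi_1Z(M)$. An acyclic space
with abelian fundamental group is contractible.
\end{proof}

\subsection{The proof of Theorem~\ref{C}}
We use two standard facts. The first is the Seifert--van Kampen theorem in the
form \cite[A.3.1]{HA}. Let $\chi$ be a functor from a small category $\cI$ to the
open subsets of a topological space $X$. If, for each $x\in X$, the full
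subcategory of objects $\sigma$ with $x\in\chi(\sigma)$ is weakly contractible,
then $\hocolim\chi\to X$ is a weak equivalence.

The second is general position. Let $g$ be a map from a finite complex to $S$
that sends a subcomplex into $S'$. Then $g$ can be approximated, relative to that
subcomplex, by maps that send the $(k-2)$-skeleton into $S'$. Indeed, missing one
given rational point on this skeleton is an open dense condition, and Baire's
theorem applies.

Model $\cT$ by a small quasi-category, and let $\cI$ be the opposite of its
category of simplices. For a simplex $\sigma$, let $\chi(\sigma)$ be the
intersection of the sets $U(M)$ over its vertices $M$. This is the set attached
to the last vertex, so it is contractible. The simplices with $x\in\chi(\sigma)$
are exactly those of $\cT_x$. Put
\[ E=\hocolim_{\sigma\in\cI}\chi(\sigma)\qquad\text{and}\qquad
   E'=\hocolim_{\sigma\in\cI}\,(\chi(\sigma)\cap S'). \]
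Then $E\simeq|\cI|\simeq T_k$, and there is a natural map $\rho\colon E\to S$. By
Proposition~\ref{stalk} and the first fact, $E'\to S'$ is a weak equivalence. We
obtain a map $\alpha\colon S'\simeq E'\to E$ of homotopy types over $S$. It has
the following properties.
\begin{enumerate}
\item[(a)] For each $M$, the restriction of $\alpha$ to $U(M)\cap S'$ extends
over $S$ to the canonical map $U(M)\to E$.
\item[(b)] The map $\alpha$ is $(k-2)$-connected. Indeed, each inclusion
$\chi(\sigma)\cap S'\subset\chi(\sigma)$ is $(k-2)$-connected by general
position, and homotopy colimits preserve the connectivity of maps.
\end{enumerate}

We claim that $\rho$ is $(k-1)$-connected. Let $i\leq k-1$, and suppose given
$g\colon D^i\to S$ together with a lift of $g|_{\partial D^i}$ to $E$. By (b), we
may assume that $g(\partial D^i)\subset S'$ and that the lift is
$\alpha\circ g$. Triangulate $D^i$ so finely that each simplex maps into some
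$U(M)$. Perturb $g$ relative to the boundary so that this remains true and the
$(k-2)$-skeleton maps into $S'$. Lift $g$ on that skeleton by $\alpha$. By (a),
the lift extends over each $(k-1)$-simplex. This proves the claim.

It follows that $T_k$ is $(k-2)$-connected and that $\pi_{k-1}(T_k)$ surjects
onto $\pi_{k-1}(S^{k-1})=\bZ$. \qed

\section{Unimodular cones in an irrational half-space}\label{sec:cones}

This section contains the proof of Lemma~\ref{cones}. Let
$\Lambda=\Hom(\bZ^k,\bZ)$, and regard $x$ as a vector in $\Lambda\otimes\bR$.

\begin{proof}[Proof of (i)]
Call a direct summand $\Lambda'\subset\Lambda$ \emph{good} if, for every open
convex cone $\Omega\subset\Lambda\otimes\bR$ containing $x$, it has a basis
$y_1,\dots,y_s$ contained in $\Omega$ such that $x=\sum a_iy_i$ with all $a_i>0$.

It suffices to show that $\Lambda$ is good. To see this, take $\Omega$ to be the
set of functionals that are positive on the given nonzero vectors. The basis of
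$\bZ^k$ dual to $y_1,\dots,y_k$ lies in $P_x$, and the given vectors have
positive coordinates with respect to it.

Let $\Lambda_0$ be the smallest direct summand whose real span contains $x$. In
that span, choose a rational simplicial cone of full dimension that contains $x$
and whose nonzero points lie in $\Omega$. It can be subdivided into cones spanned
by bases of $\Lambda_0$ \cite[\S2.6]{Ful}. By the minimality of $\Lambda_0$, the
point $x$ lies on no proper face of any of them. So $\Lambda_0$ is good.

Now suppose that $\Lambda'$ is good and that $\Lambda''=\Lambda'\oplus\bZ e$ is a
direct summand. Given $\Omega$, we find $u\in(e+\Lambda')\cap\Omega$ by adding to
$e$ a large multiple of a vector in $\Lambda'\cap\Omega$. Next choose a basis
$y_1,\dots,y_s$ of $\Lambda'$ as above, for a cone $\Omega'\subset\Omega$. As
$\Omega'$ shrinks to the ray of $x$, the length of $y_1$ tends to infinity,
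because that ray contains no lattice point. So the direction of $y_1-u$ tends to
that of $x$, and we can arrange that $y_1-u\in\Omega$. Then
$y_1-u,y_2,\dots,y_s,u$ is a basis of $\Lambda''$ contained in $\Omega$, and
\[ x=a_1(y_1-u)+a_2y_2+\dots+a_sy_s+a_1u. \]
Thus $\Lambda''$ is good. By induction, $\Lambda$ is good.
\end{proof}

\begin{proof}[Proof of (ii)]
Suppose not. Then there is an $m$ such that, for infinitely many $j$, some
coordinate functional $y_j$ of $C_j$ satisfies $y_j(v)\leq m$. For $w\in\bZ^k$,
choose $N>0$ with $Nv\pm w\in P_x$. Both vectors lie in $C_j$ for large $j$, and
then $|y_j(w)|\leq Nm$. Letting $w$ run through a basis, we see that the $y_j$
take only finitely many values in $\Lambda$. Some nonzero $y$ therefore occurs
infinitely often, and it is nonnegative on $\bigcup_jC_j=P_x$. It is then
nonnegative on the real half-space $x\geq0$, so it is a positive multiple of $x$.
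This contradicts the irrationality of $x$.
\end{proof}

\end{document}
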